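\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\vir}{\textup{vir}}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\Aut}{Aut}

\theoremstyle{definition}
\newtheorem{definition}{Definition}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem*{thmA}{Theorem \ref{thm:inv}}
\newtheorem*{thmB}{Theorem \ref{thm:bun}}
\newtheorem*{thmC}{Theorem \ref{thm:fano}}

\title[Inverse Localization]{Inverse Localization and Tautological Gromov-Witten Classes}
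\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Levine-Pandharipande conjecture, that Gromov-Witten classes are tautological, for the moduli spaces of stable bundles of coprime rank and degree on a curve and for all smooth Fano threefolds. The main tool is a way of solving the virtual localization formula for one component of the fixed locus.
\end{abstract}

\maketitle

\section{Introduction and Background}

Fix a smooth complex projective variety $X$, a curve class $\beta$, and integers $g,n$ with $2g-2+n>0$. The space of stable maps $\Mb_{g,n}(X,\beta)$ has an evaluation map $\ev$ to $X^n$ and a stabilization map $\rho$ to $\Mb_{g,n}$. The \emph{Gromov-Witten classes} of $X$ are
\begin{align*}
\Omega^X_{g,n,\beta}(\gamma)=\rho_*\big(\ev^*\gamma\cap[\Mb_{g,n}(X,\beta)]^{\vir}\big)\in H^*(\Mb_{g,n}),\qquad \gamma\in H^*(X^n).
\end{align*}
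We call $X$ \emph{tautological} if all of them lie in the tautological subring $RH^*(\Mb_{g,n})$. This is a strong condition: for instance, it forces every Gromov-Witten class of odd degree to vanish.

The first examples came from the virtual localization formula of Graber-Pandharipande \cite{GP}, which shows that toric and flag varieties are tautological. Graber-Vakil \cite{GV} extended the formula to relative stable maps, and Molcho-Routis \cite{MoR} to Kim's logarithmic stable maps. The study of the tautological ring is a principal application of these formulas. Using relative localization, Faber-Pandharipande \cite{FP} showed that relative maps to $\PP^1$ give tautological classes, and Janda \cite{J} went on to treat all curves. A conjecture of Levine-Pandharipande \cite{LP}, in the form given to it in \cite{ABPZ}, predicts that \emph{every} smooth projective variety is tautological.

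Localization has an evident limitation, which is that most varieties carry no torus action. Two other methods are available. Teleman's classification \cite{Te} applies when quantum cohomology is semisimple. Degeneration was used by Arg\"uz-Bousseau-Pandharipande-Zvonkine \cite{ABPZ} for complete intersections in projective space. By means of logarithmic stable maps, Maulik-Ranganathan \cite{MaR} extended this to every variety with a normal crossings degeneration whose strata are tautological, and in particular to many toric complete intersections.

In this paper we place the variety of interest inside the fixed locus of a larger one and read the localization formula backwards. Throughout, $T=\CC^*$.

\begin{thmA}[Inverse Localization]
Let $T$ act on a smooth projective variety $W$, and let $q:W\to Y$ be an invariant morphism to a projective variety. Let $F$ be a component of $W^T$ such that $T$ acts nontrivially on $\det N_{F/W}$. Assume that the other components of $W^T$ are tautological, and that the classes $\Omega^F_{g,n,\beta}(\gamma)$ are tautological whenever $q_*\beta=0$. Then $F$ is tautological.
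\end{thmA}

\noindent Our main application is the following.

\begin{thmB}
Let $\Sigma$ be a smooth projective curve of genus at least $2$, and let $\Lambda$ be a line bundle on $\Sigma$ of degree prime to $r$. The moduli space $M_\Sigma(r,\Lambda)$ of stable bundles of rank $r$ and determinant $\Lambda$ is tautological.
\end{thmB}

\noindent For $r\ge 2$ these Fano varieties have no vector fields. They also have odd cohomology, so their quantum cohomology is not semisimple. The only case of Theorem \ref{thm:bun} that we know in the literature is rank $2$ and genus $2$, where the moduli space is an intersection of two quadrics. We also settle a case which Maulik-Ranganathan anticipate in \cite{MaR} and leave for future work.

\begin{thmC}
Every smooth Fano threefold is tautological.
\end{thmC}

\noindent These results hold in all genera and curve classes, with arbitrary insertions. We do not prove the conjecture in general.

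Several of the ideas we use are borrowed. Twisting by an ample line bundle, so that the unknown term of a localization formula becomes a pole, is the idea of Fan's work on projective bundles \cite{F}; Theorem \ref{thm:inv} carries it to arbitrary $T$-varieties. Fixed loci of stable maps for arbitrary $T$-actions were studied by Musta\c{t}\v{a}-Musta\c{t}\v{a} \cite{MM}. The compatibility of the conjecture with blowing up, which we recover in Corollary \ref{cor:blow}, is recorded in \cite{MaR} on the basis of \cite{F,HLR}. The chain of flips in section 5 is that of Thaddeus \cite{Th1} in rank $2$. In higher rank we separate the walls by adding a full flag, as Mochizuki \cite{Mo} does on surfaces.

\section{Tautological Gromov-Witten Classes}

We first fix conventions and collect the results that we quote. Cohomology has rational coefficients, and a disconnected variety is tautological if its components are. Curve classes lie in $H_2(X,\ZZ)$ modulo torsion. Nothing is lost by this in Theorems \ref{thm:bun} and \ref{thm:fano}, since the varieties there have torsion free $H_2$. The rings $RH^*(\Mb_{g,n})$ contain the $\psi$ and $\lambda$ classes and are preserved by pushforward along forgetful and gluing maps. Being tautological is a deformation invariant property. We will use the following theorems.

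\begin{itemize}
\item[(A)] Projective spaces \cite{GP}, smooth curves \cite{J}, and smooth complete intersections in projective space \cite{ABPZ} are tautological.
\item[(B)] \cite[Theorem C]{MaR} Let $\mathcal X\to S$ be a projective morphism from a smooth variety to a smooth curve, and let $\mathcal X_0$ be a fiber which is a reduced simple normal crossings divisor. If the closed strata of $\mathcal X_0$ are tautological and have torsion free $H_2$, then the general fiber is tautological.
\item[(C)] \cite[Corollary D]{MaR} A smooth hypersurface in a toric variety is tautological if it is general for its Newton polytope and this polytope has a regular unimodular triangulation.
\end{itemize}

In \cite{MaR} the curve $S$ of (B) is proper and all singular fibers have simple normal crossings. One reduces to that case by compactifying and applying semistable reduction away from $0$, with a base change \'etale over $0$. The torsion hypothesis is included only to match our convention.

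\begin{lem}\label{lem:sep}
Let $I$ be a finite set of curve classes on $X$. If $\sum_{\beta\in I}\Omega^X_{g,n,\beta}(\gamma)$ is tautological for all $n$ and $\gamma$, then so is each term of the sum.
\end{lem}

\begin{proof}
Insert classes $D_1,\dots,D_j\in H^2(X)$ at new markings and then forget these markings. By the divisor equation, $\sum_{\beta\in I}P(\beta)\,\Omega^X_{g,n,\beta}(\gamma)$ is tautological for every polynomial function $P$ on $H_2(X,\QQ)$. Polynomials separate the points of $I$.
\end{proof}

Together with Behrend's product formula \cite{B}, the lemma shows that a product of tautological varieties is tautological. In particular Jacobians are tautological, since they deform to products of elliptic curves.

Localization produces more general classes than the $\Omega^X_{g,n,\beta}(\gamma)$. Write $\pi$ and $f$ for the universal curve and the universal map.

\begin{definition}
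A \emph{decorated class} of degree $\beta$ is a class $\rho_*(\Theta\cap[\Mb_{g,n}(X,\beta)]^{\vir})$, where $\Theta$ is a polynomial in evaluation classes, cotangent line classes $\psi_i$, and classes $\ch_j(R\pi_*f^*V)$ for vector bundles $V$ on $X$.
\end{definition}

\begin{lem}\label{lem:dec}
Let $I$ be a set of effective curve classes which contains $0$ and all effective summands of its elements. If the Gromov-Witten classes of $X$ with degree in $I$ are tautological, then so are the decorated classes with degree in $I$.
\end{lem}

\begin{proof}
This is standard. Suppose first that $\Theta$ is a monomial without Chern characters. The difference $\psi_i-\rho^*\psi_i$ is the boundary divisor on which the $i$-th marking lies alone on a rational tail. The term $\rho^*\psi_i$ is removed by the projection formula. By the splitting axiom, the boundary term is a combination of decorated classes whose degrees are summands of $\beta$ and which have fewer $\psi$ factors. We conclude by induction on the number of these factors.

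In general, apply Grothendieck-Riemann-Roch \cite[Appendix 1]{CG} to one Chern character in $\Theta$. It replaces this factor by polynomials in $\psi$ and evaluation classes on $\Mb_{g,n+1}(X,\beta)$, on $\Mb_{g,n}(X,\beta)$, and on the boundary divisors. The other Chern characters pull back to these spaces as sums of classes of the same type and evaluation classes. By the splitting axiom, we obtain forgetful and gluing pushforwards of decorated classes with degree in $I$ and fewer Chern characters. A second induction finishes the proof.
\end{proof}

We write $\PP(E)$ for the bundle of lines in a vector bundle $E$.

\begin{lem}\label{lem:fib}
Let $E$ be a vector bundle of rank $r$ on any smooth projective variety $X$. The Gromov-Witten classes of $\PP(E)$ in degrees contracted to $X$ are tautological. In particular, the degree $0$ classes of $X$ are tautological.
\end{lem}

\begin{proof}
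The moduli space $\mathcal M$ in question is the bundle over $X$ associated to $E$ with fiber $\Mb_{g,n}(\PP^{r-1},d)$. We have
\begin{align*}
[\mathcal M]^{\vir}=e(\mathbb E^\vee\boxtimes T_X)\cap[\mathcal M/X]^{\vir},
\end{align*}
where $\mathbb E$ is the Hodge bundle. The cohomology of $\PP(E)$ is generated over $H^*(X)$ by the hyperplane class $\zeta$. The pushforward of $\prod \ev_i^*\zeta^{a_i}\cap[\mathcal M/X]^{\vir}$ to $X\times\Mb_{g,n}$ is obtained by substituting the Chern classes of $E$ into a $GL_r$-equivariant Gromov-Witten class of $\PP^{r-1}$. By localization for the maximal torus \cite{GP}, it lies in $H^*(X)\otimes RH^*(\Mb_{g,n})$. So does the Euler class above, and it remains to integrate over $X$.
\end{proof}

\section{The Fixed Loci}

Let $T$ act on a smooth projective variety $W$, with equivariant parameter $t$. For $\gamma\in H_T^*(W^n)$, the formula of \cite{GP} reads
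\begin{align}\label{eq:loc}
\rho_*\big(\ev^*\gamma\cap[\Mb_{g,n}(W,\beta)]_T^{\vir}\big)=\sum_{\Phi}\rho_*\Big(\frac{\ev^*\gamma\cap[\Phi]^{\vir}}{e_T(N_\Phi^{\vir})}\Big),
\end{align}
where $\Phi$ runs over the components of the fixed locus. The left side is a polynomial in $t$, while the terms on the right are Laurent polynomials. The orbits of $T$ may move in families and break, so we cannot evaluate these terms. We only need their shape.

After replacing $T$ by a finite cover, it acts on the universal curve over the fixed locus, and the universal map is equivariant. A component of the source of a fixed map is of one of two types. Either it maps into $W^T$, and then $T$ acts on it trivially by stability; or it is a copy of $\PP^1$ with nontrivial action, whose special points lie among its two fixed points. Call a node \emph{breaking} if it joins components of different types. Cutting the curve at the breaking nodes gives connected pieces of two kinds:

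\begin{itemize}
\item \emph{Fixed pieces}, which are stable maps to a component of $W^T$.
\item \emph{Moving pieces}, which are chains of rational curves with at most two marked points or breaking nodes in total.
\end{itemize}

\noindent A closed cycle of moving components would be the whole curve, with $(g,n)=(1,0)$, and so does not occur. Let $\Gamma$ be the graph whose vertices are the pieces and whose edges are the breaking nodes. We label each vertex $v$ by its kind, genus $g_v$, markings and degree $\beta_v$, and write $n_v$ for its number of markings and edges. A fixed vertex is also labelled by the component $F_v\subset W^T$ to which it maps.

\begin{lem}\label{lem:graph}
The graph $\Gamma$ is locally constant on the fixed locus. Suppose that for every fixed vertex $v$ of $\Gamma$, the decorated classes of $F_v$ of degree $\beta_v$ are tautological. Then the contribution of $\Gamma$ to \eqref{eq:loc} lies in $RH^*(\Mb_{g,n})[t,t^{-1}]$.
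\end{lem}

\begin{proof}
Near a node the universal curve has an equivariant local equation $xy=u$, where $x,y$ are weight vectors and $u$ is a function on the base. The node is breaking when exactly one of the two weights is zero. In that case $u=0$, because $T$ acts trivially on the base. Hence breaking nodes persist, and they are not limits or generizations of other nodes. This proves the first claim.

Let $\mathcal M_v=\Mb_{g_v,n_v}(F_v,\beta_v)$ if $v$ is fixed. If $v$ is moving, let $\mathcal M_v$ be the open and closed substack of $\Mb_{0,n_v}(W,\beta_v)^T$ on which no component maps into $W^T$. In both cases $\mathcal M_v$ is a union of fixed loci in a space of maps to $W$, so it has a virtual class and a virtual normal bundle $N_v$. For fixed $v$, these are the usual virtual class and $R\pi_*f^*N_{F_v/W}$.

The locus with graph $\Gamma$ is the quotient by $\Aut\Gamma$ of the fiber product of the $\mathcal M_v$ over the diagonals of the varieties $F_e$, where $F_e$ is the fixed component containing the image of the node $e$. By the normalization sequence, its virtual tangent complex is obtained from that of the pieces by removing $T_W|_{F_e}=T_{F_e}\oplus N_{F_e/W}$ and adding the smoothing line at each breaking node. The smoothing line has a nonzero weight $w_e$. We separate fixed and moving parts as in \cite{GP}. The contribution of $\Gamma$ is then the pushforward from $\prod_v\mathcal M_v$ of
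\begin{align*}
\frac{\ev^*\gamma}{|\Aut\Gamma|}\ \prod_e\frac{[\Delta_{F_e}]\,e_T(N_{F_e/W})}{w_et-\psi_e-\psi_e'}\ \cap\ \prod_v\frac{[\mathcal M_v]^{\vir}}{e_T(N_v)}.
\end{align*}
Expand the denominators and apply the K\"unneth formula to $\gamma$ and to the diagonals. We get a finite sum, with coefficients in $\QQ[t,t^{-1}]$, of exterior products of classes on the $\mathcal M_v$.

Pieces of genus $0$ with $n_v\le2$ are contracted by stabilization, and every moving piece is of this type. The map $\prod_v\mathcal M_v\to\Mb_{g,n}$ therefore factors through the product of the $\Mb_{g_v,n_v}$ over the fixed vertices with $2g_v-2+n_v>0$, followed by forgetful and gluing maps. These vertices contribute decorated classes, and the others contribute scalars.
\end{proof}

\section{The Inverse Localization Theorem}

\subsection{Twisting the Target}
Let $q:W\to Y$ be an invariant morphism to a projective variety. Fix an ample line bundle $A$ on $Y$ and a $T$-linearized ample line bundle $H$ on $W$. We use the letter $A$ also for its pullbacks. For $k\in\ZZ$, let $P_k\to Y$ be the $T$-torsor of $A^k$ and put
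\begin{align*}
W_k=(P_k\times_YW)/T,
\end{align*}
the quotient by the antidiagonal action. Since $T$ is commutative, it still acts on $W_k$. Zariski locally over $Y$, the spaces $W_k$ and $W$ are equivariantly isomorphic, with transition maps given by the action of $T$. Consequently:

\begin{itemize}
\item $W_k$ is smooth, and $W_k^T=W^T$.
\item $H$ induces a line bundle $H_k$ which is ample relative to $Y$, so $W_k$ is projective. If $H$ has weight $j$ on a fixed component $F$, then $H_k|_F=H|_F\otimes A^{kj}$.
\item If $N_{F/W}=\bigoplus_w N_w$ is the weight decomposition, then $N_{F/W_k}=\bigoplus_w N_w\otimes A^{kw}$.
\end{itemize}

\noindent Thus we can change the normal bundles without changing the fixed components. If $\nu$ is the weight of $\det N_{F/W}$ and $\beta$ is a curve class on $F$, then
\begin{align}\label{eq:deg}
\deg_\beta N_{F/W_k}=\deg_\beta N_{F/W}+k\nu\,(A\cdot\beta).
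\end{align}

\begin{thm}[Inverse Localization]\label{thm:inv}
Let $F$ be a component of $W^T$ with $\nu\neq0$. Assume that the other components of $W^T$ are tautological, and that the classes $\Omega^F_{g,n,\beta}(\gamma)$ are tautological whenever $q_*\beta=0$. Then $F$ is tautological.
\end{thm}

\begin{proof}
To an effective class $\beta$ on $F$ attach the pair $(A\cdot\beta,H\cdot\beta)$ of nonnegative integers. We use induction on this pair in the lexicographic order, treating all $g$, $n$ and $\gamma$ at once. The pairs $(0,b)$ are covered by the hypothesis. Fix $(a,b)$ with $a>0$, and let $I$ be the finite set of effective classes with this pair. By induction and Lemma \ref{lem:dec}, the decorated classes of $F$ with a smaller pair are tautological. So are all decorated classes of the other fixed components.

Fix $g$, $n$ and $\gamma\in H^*(F^n)$. Write $N=N_{F/W_k}$, and for $\beta\in I$ put
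\begin{align*}
m_\beta=\deg_\beta N+(1-g-n)\rk N.
\end{align*}
Since $\nu a\neq0$, by \eqref{eq:deg} we can choose $k$ so that every $m_\beta$ is positive. Let $\tilde\gamma\in H^*_T(W_k^n)$ be the equivariant pushforward of $\gamma$. Apply \eqref{eq:loc} to $W_k$ and $\tilde\gamma$, and sum over the finitely many effective classes on $W_k$ of $A$-degree $a$ and $H_k$-degree $b+kja$.

The fixed maps with image in $F$ form the spaces $\Mb_{g,n}(F,\beta)$ with $\beta\in I$. Such a space contributes
\begin{align}\label{eq:lead}
\rho_*\Big(\frac{\ev^*\gamma\,\prod_{i=1}^n\ev_i^*e_T(N)}{e_T(R\pi_*f^*N)}\cap[\Mb_{g,n}(F,\beta)]^{\vir}\Big)=c_\beta\,t^{-m_\beta}\big(\Omega^F_{g,n,\beta}(\gamma)+O(t^{-1})\big),
\end{align}
where $c_\beta\neq0$ is a product of integer powers of the weights of $N$.

Consider any other fixed map, and suppose that it has a fixed piece $v$ in $F$. The rest of the curve contains a moving component, so its class $R$ is effective and nonzero. If $A\cdot R>0$, then $A\cdot\beta_v<a$. If $A\cdot R=0$, then $R$ lies in fibers over $Y$, so $A\cdot\beta_v=a$ and $b-H\cdot\beta_v=H_k\cdot R>0$. In both cases the pair of $\beta_v$ is smaller than $(a,b)$. By Lemma \ref{lem:graph}, all the other contributions are tautological.

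The left side of \eqref{eq:loc} has no negative powers of $t$, and \eqref{eq:lead} has only negative powers. Hence the sum of \eqref{eq:lead} over $\beta\in I$ is tautological.

It remains to separate the elements of $I$, for which we repeat the argument of Lemma \ref{lem:sep}. Use up to $|I|$ additional markings, and take $|k|$ so large that $m_\beta>|I|\,(\rk N+\dim F)$ for all $\beta\in I$. For $D\in H^2(F)$, the class $t^{\rk N+\dim F}D/e_T(N)$ is a polynomial in $t$. Insert its pushforward to $W_k$ at an additional marking, and then forget that marking. By the divisor equation this multiplies \eqref{eq:lead} by $t^{\rk N+\dim F}(D\cdot\beta)$, and the powers of $t$ remain negative. Thus the sum of \eqref{eq:lead} over $I$ stays tautological when weighted by any polynomial in $\beta$ of degree at most $|I|$. So each term \eqref{eq:lead} is tautological, and its leading coefficient is $c_\beta\,\Omega^F_{g,n,\beta}(\gamma)$.
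\end{proof}

\subsection{Projective Bundles, Blowups and Flips}

\begin{cor}\label{cor:proj}
Let $E$ be a nonzero vector bundle on $X$. Then $\PP(E)$ is tautological if and only if $X$ is.
\end{cor}

\begin{proof}
Take $W=\PP(E\oplus\OO)$ and $Y=X$, with $T$ scaling $E$. The fixed components are $\PP(E)$ and $X$, and both have $\nu\ne0$. Their contracted classes are covered by Lemma \ref{lem:fib}.
\end{proof}

\begin{cor}\label{cor:blow}
Let $Z\subset X$ be a smooth tautological subvariety. Then $\Bl_ZX$ is tautological if and only if $X$ is. In dimension at most $3$, being tautological is a birational invariant.
\end{cor}

\begin{proof}
We may assume that $Z$ is connected and of codimension at least $2$. Take $W=\Bl_{Z\times0}(X\times\PP^1)$ and $Y=X$, with $T$ acting on $\PP^1$. The fixed components are $\Bl_ZX$, $Z$ and $X$. The first and last are divisors, so they have $\nu\neq0$. On $X$ only the degree $0$ is contracted. A stable map to $\Bl_ZX$ of nonzero contracted degree lies in a fiber of the exceptional divisor $\PP(N_{Z/X})$. The virtual class is that of the space of maps to this divisor, capped with $e(R^1\pi_*f^*\OO(-1))$. The resulting classes are tautological by Lemmas \ref{lem:dec} and \ref{lem:fib}, so Theorem \ref{thm:inv} applies in both directions. The last assertion follows from weak factorization \cite{AKMW}, as the centers are points and curves.
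\end{proof}

We will use these corollaries through the following description of a simple wall. It is due to Thaddeus \cite[\S4]{Th2} and is a consequence of Luna's slice theorem. Let $\mathfrak X=[V/G]$, where $G$ is reductive and $V$ is smooth and quasiprojective with a projective good quotient. Let $\ell$ be a line bundle on $\mathfrak X$. Assume that

\begin{itemize}
\item the stabilizer of each closed point is trivial or $\CC^*$, and the points of the second kind form a closed substack $Z\times B\CC^*$;
\item at these points $\CC^*$ acts nontrivially on $\ell$, and with weights in $\{0,\pm1\}$ on the tangent space.
\end{itemize}

\noindent Then the GIT quotients $X_\pm$ defined by $\ell^{\pm1}$, relative to the good quotient, are smooth and projective. They contain $\PP(N_\pm)$, where $N_\pm$ are the two weight summands of the normal bundle of $Z\times B\CC^*$, and their blowups along $\PP(N_\pm)$ are isomorphic. If one summand vanishes, the projectivization of the other is a whole connected component, which the blowup removes. From Corollaries \ref{cor:proj} and \ref{cor:blow} we obtain:

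\begin{cor}\label{cor:flip}
In this situation, if $Z$ is tautological, then $X_+$ is tautological if and only if $X_-$ is.
\end{cor}

\section{Moduli of Vector Bundles}

\subsection{Symmetric Products}
The induction on the rank starts from symmetric products of the curve.

\begin{lem}\label{lem:sym}
For every smooth projective curve $\Sigma$ and every $d\geq 0$, the variety $\Sym^d\Sigma$ is tautological.
\end{lem}

\begin{proof}
We may assume $d>0$. In genus $0$ or $1$, the variety $\Sym^d\Sigma$ is a projective bundle over a point or an elliptic curve. In higher genus, degenerate $\Sigma$ to a union $\Sigma_0=\Sigma_1\cup_p\Sigma_2$ of two smooth curves of smaller genus, in a family with smooth total space. By \cite{R}, the relative Hilbert scheme of $d$ points is smooth. Its central fiber is a reduced chain of $d+1$ smooth components, which meet transversally along the locus of subschemes that are not Cartier. We identify the strata.

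An ideal of colength $d$ which is not invertible has the form $\OO_{\Sigma_1}(-D_1-p)\oplus\OO_{\Sigma_2}(-D_2-p)$, with $D_i$ effective and $\deg D_1+\deg D_2=d-1$. So the double loci are the products $\Sym^a\Sigma_1\times\Sym^b\Sigma_2$ with $a+b=d-1$.

Now let $a+b=d$. On $\Sym^a\Sigma_1\times\Sym^b\Sigma_2$, the line bundles $\ell_i=\OO(D_i)|_p$ have canonical sections $s_i$. Their common zero locus is $\Sym^{a-1}\Sigma_1\times\Sym^{b-1}\Sigma_2$, which is empty if $ab=0$. The blowup of this locus parametrizes $(D_1,D_2)$ together with a line $\lambda\subset\ell_1\oplus\ell_2$ containing $(s_1,-s_2)$. The kernel of
\begin{align*}
\OO_{\Sigma_1}(-D_1)\oplus\OO_{\Sigma_2}(-D_2)\longrightarrow\ell_1^\vee\oplus\ell_2^\vee\longrightarrow\lambda^\vee
\end{align*}
is a flat family of ideals of colength $d$ in $\OO_{\Sigma_0}$, and the ideal determines $(D_1,D_2,\lambda)$. So the blowup maps bijectively, hence isomorphically, onto a component of the central fiber. All $d+1$ components arise in this way.

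By induction on the genus and Corollary \ref{cor:blow}, all strata are tautological. Their homology is torsion free, so (B) applies.
\end{proof}

\subsection{Flagged Pairs}
From now on $\Sigma$ has genus $h\ge2$, and $x\in\Sigma$ is a fixed point. A \emph{pair} $(E,s)$ is a vector bundle of rank $r\ge1$ and degree $d$ together with a section. A \emph{subobject} $(E',v)$ consists of a subbundle $0\subseteq E'\subseteq E$ and a number $v\in\{0,1\}$, where $v=1$ is allowed only if $s\in H^0(E')$. For rational $\tau\geq0$ set
\begin{align*}
\theta_\tau(E',v)=\deg E'+\tau v-\frac{d+\tau}{r}\rk E'.
\end{align*}
The pair is $\tau$-semistable if $\theta_\tau\le0$ on all subobjects. Let $\mathfrak P_\tau$ be the stack of $\tau$-semistable pairs. We use $\tau=0$ only when $d>r(2h-2)$.

The stack $\mathfrak P_\tau$ is the quotient of a quasiprojective scheme by a general linear group, and has a projective good quotient. For $\tau>0$ this is the construction of the moduli space of semistable pairs \cite{HL,Th2}. For $\tau=0$, the stack is the vector bundle with fiber $H^0(E)$ over the stack of semistable bundles. The scalars contract its fibers, so its good quotient is the moduli space of semistable bundles.

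\begin{lem}\label{lem:det}
If $r\ge2$, the morphism $\det:\mathfrak P_\tau\to\Pic^d\Sigma$ is smooth.
\end{lem}

\begin{proof}
This is clear for $\tau=0$. For $\tau>0$ we have $s\neq0$, since otherwise $(0,1)$ destabilizes. The obstructions relative to $\Pic^d\Sigma$ lie in the cokernel of the map $H^1(\mathcal End_0E)\to H^1(E)$ given by evaluation on $s$. As $r\ge2$, the sheaf map $\mathcal End_0E\to E$ is generically surjective, so this cokernel vanishes.
\end{proof}

In rank greater than $2$, the closed points of $\mathfrak P_\tau$ can have large stabilizers, and Corollary \ref{cor:flip} does not apply. To correct this we add a full flag $F_1\subset\dots\subset F_r=E_x$. Fix rational weights $\alpha_1>\dots>\alpha_r$ which are \emph{generic}, meaning that any two disjoint nonempty sets of weights have different averages. For a subbundle $E'$, let $\alpha(E')$ be the sum of the $\alpha_i$ for which $E'_x\cap F_i\neq E'_x\cap F_{i-1}$. For $\sigma\in\QQ$ set
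\begin{align*}
\theta'_\sigma(E',v)=\alpha(E')+\sigma v-c\rk E',\qquad c=\frac{\alpha(E)+\sigma}{r}.
\end{align*}
When $\tau=0$ we always take $\sigma>0$.

\begin{definition}\label{def:stab}
A flagged pair is \emph{$(\tau,\sigma)$-semistable} if $(\theta_\tau,\theta'_\sigma)\le(0,0)$ in the lexicographic order on all subobjects. It is \emph{stable} if equality holds only for $(0,0)$ and $(E,1)$. We write $\mathfrak N(\tau,\sigma)$ for the stack of semistable flagged pairs with discrete data $(r,d,\alpha)$. The parameter $(\tau,\sigma)$ is \emph{regular} if all of them are stable.
\end{definition}

This is a GIT condition. On the flag bundle over $\mathfrak P_\tau$, the rational line bundle
\begin{align*}
\mathcal L_\sigma=\bigotimes_i(F_i/F_{i-1})^{c-\alpha_i}
\end{align*}
is relatively ample. A one parameter degeneration of $(E,s)$ is a filtration by subbundles $E^{\ge w}$, $w\in\ZZ$, with $s\in H^0(E^{\ge0})$. Put $v_w=1$ for $w\le0$ and $v_w=0$ for $w>0$. The limit lies in $\mathfrak P_\tau$ exactly when $\theta_\tau(E^{\ge w},v_w)=0$ for all $w$. The weight of $\mathcal L_\sigma$ at the limit is $-\sum_w\theta'_\sigma(E^{\ge w},v_w)$. Every subobject with $\theta_\tau=0$ occurs in such a filtration with two steps. By the relative Hilbert-Mumford criterion \cite{GHH}, Definition \ref{def:stab} is therefore (semi)stability for $\mathcal L_\sigma$ relative to the good quotient of $\mathfrak P_\tau$. In particular, $\mathfrak N(\tau,\sigma)$ has a projective good quotient $N(\tau,\sigma)$.

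The automorphism group of a flagged pair is open in an affine space, hence connected. It is thus trivial for a stable flagged pair. So for regular parameters, $\mathfrak N(\tau,\sigma)=N(\tau,\sigma)$ is a smooth projective variety. For $r=1$ it is $\Sym^d\Sigma$.

Omitting $s$, $v$, $\tau$ and $\sigma$, the same construction gives the projective moduli space $U(r,d,\alpha)$ of semistable flagged bundles. By genericity these are all stable, with automorphism group $\CC^*$. The scalars act on $F_1$ with weight one, so there is a universal bundle and the moduli stack is $U(r,d,\alpha)\times B\CC^*$. The morphism $\det:U(r,d,\alpha)\to\Pic^d\Sigma$ is smooth.

\subsection{Description of the Walls}

\begin{lem}\label{lem:wall}
The closed points of $\mathfrak N(\tau,\sigma)$ which are not stable have stabilizer $\CC^*$. They form a finite disjoint union of substacks $N'\times U''\times B\CC^*$, where $N'$ is a moduli space of flagged pairs for a regular parameter and $U''$ is a moduli space of flagged bundles, both of rank less than $r$. The stabilizer acts nontrivially on $\det E_x$, and with weights in $\{0,\pm1\}$ on the tangent space.
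\end{lem}

\begin{proof}
A closed point is isomorphic to its degeneration along any subobject with $(\theta_\tau,\theta'_\sigma)=(0,0)$. It is therefore a direct sum of stable summands on which $\theta_\tau$ and $\theta'_\sigma$ vanish. The weights $\alpha_i$ are partitioned among the summands.

Exactly one summand has $v=1$. It has positive rank, because $(\tau,\sigma)>(0,0)$. Each of the others is a flagged bundle whose weights have average $c$. By genericity there is at most one of these. So a closed point which is not stable has the form $(E',s)\oplus E''$, with both summands stable and of positive rank.

The set of weights carried by $E''$ determines the discrete data of both summands, so there are finitely many possibilities. Conversely, any sum of a semistable flagged pair and a semistable flagged bundle with such data is semistable. The parameter $(\tau,\sigma)$ is regular for the data of $E'$, since otherwise we would obtain two bundle summands of average weight $c$. This gives the substacks $N'\times U''\times B\CC^*$, where $\CC^*$ scales $E''$.

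The stabilizer of a closed point is connected and reductive. An automorphism of $E$ which is the identity on $E_x$ is unipotent, so the stabilizer embeds in the Borel subgroup of $GL(E_x)$ fixing the flag. It is therefore a torus. It commutes with the scaling of $E''$, so it preserves both summands and equals $\CC^*$. This group has weight $\rk E''\neq 0$ on $\det E_x$. The deformation complex is built from $\mathcal End\,E$ and $E$, on which the weights are $0$ and $\pm1$.
\end{proof}

If we fix the determinant of $E$, the walls are fiber products over the Picard variety and not products of smaller moduli spaces. For the induction to close, we therefore let the determinant vary over an arbitrary tautological base.

\begin{lem}\label{lem:ind}
Let $(r,d,\alpha)$ be discrete data with $\alpha$ generic.
\begin{enumerate}
\item For every regular parameter, $N(\tau,\sigma)$ is tautological.
\item For every tautological variety $B$ and every morphism $\Lambda:B\to\Pic^d\Sigma$, the variety $B\times_{\Pic^d\Sigma}U(r,d,\alpha)$ is tautological.
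\end{enumerate}
\end{lem}

\begin{proof}
We use induction on $r$. For $r=1$, (1) is Lemma \ref{lem:sym}, and the variety in (2) is $B$. Let $r\ge2$, and denote base change along $\Lambda$ by a subscript $B$. By Lemma \ref{lem:det}, the stack $\mathfrak N(\tau,\sigma)_B$ is smooth. It has the projective good quotient $N(\tau,\sigma)_B$. We claim that $N(\tau,\sigma)_B$ is tautological for every regular parameter.

First fix $\tau$ and vary $\sigma$. Stability changes at only finitely many values $\sigma_0$, since $\alpha(E')$ takes finitely many values. We have $\mathcal L_{\sigma_0\pm\epsilon}=\mathcal L_{\sigma_0}\otimes(\det E_x)^{\pm\epsilon/r}$. So for small $\epsilon>0$, the spaces $N(\tau,\sigma_0\pm\epsilon)_B$ are the quotients of $\mathfrak N(\tau,\sigma_0)_B$ defined by $(\det E_x)^{\pm1}$. By Lemma \ref{lem:wall}, we are in the situation of Corollary \ref{cor:flip}, and $Z$ is a disjoint union of varieties
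\begin{align*}
B\times_{\Pic^d\Sigma}(N'\times U'')=(B\times N')\times_{\Pic^{d''}\Sigma}U''.
\end{align*}
Here $d''=\deg E''$, and $B\times N'$ maps to $\Pic^{d''}\Sigma$ by $(b,E')\mapsto\Lambda(b)\otimes(\det E')^{-1}$. By (1) in lower rank, $B\times N'$ is tautological. By (2) in lower rank, so is $Z$. Hence crossing $\sigma_0$ does not affect the claim.

Next vary $\tau$. The derivative of $\theta_\tau$ in $\tau$ and that of $\theta'_\sigma$ in $\sigma$ both equal $v-\rk E'/r$. This vanishes only on $(0,0)$ and $(E,1)$. On any other subobject, $\theta_\tau$ can vanish only if $\tau\in\frac1{r!}\ZZ$. Off this discrete set, $N(\tau,\sigma)$ is independent of $\sigma$ and locally constant in $\tau$. At a point $\tau_0$ of the set, the equality of the derivatives gives
\begin{align*}
N(\tau_0,\sigma)=N(\tau_0+\epsilon,\sigma)\ \text{ for }\sigma\gg0,\qquad N(\tau_0,\sigma)=N(\tau_0-\epsilon,\sigma)\ \text{ for }\sigma\ll0,
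\end{align*}
the second when $\tau_0>0$. So every regular parameter is joined to one with $\tau\gg0$ by finitely many crossings of the kind already treated. For $\tau\gg0$ the moduli space is empty, because the line subbundle $L$ generated by $s$ has $\theta_\tau(L,1)\geq\tau-(d+\tau)/r>0$. This proves the claim.

Taking $B=\Pic^d\Sigma$, which is tautological, gives (1). For (2), we may tensor by a line bundle and assume $d>r(2h-2)$. For small $\sigma>0$, genericity shows that a flagged pair is $(0,\sigma)$-stable exactly when the flagged bundle is stable and $s\neq0$. Thus $N(0,\sigma)_B$ is the projectivization of the vector bundle on $U(r,d,\alpha)_B$ with fiber $H^0(E)$. Now (2) follows from Corollary \ref{cor:proj}.
\end{proof}

\begin{thm}\label{thm:bun}
If $r$ and $\deg\Lambda$ are coprime, then $M_\Sigma(r,\Lambda)$ is tautological.
\end{thm}

\begin{proof}
Apply Lemma \ref{lem:ind}(2) with $B$ the point $\Lambda$. By coprimality, a flagged bundle is stable exactly when its underlying bundle is. So the full flag bundle of $E_x$ over $M_\Sigma(r,\Lambda)$ is tautological. It is a tower of projective bundles, and we descend by Corollary \ref{cor:proj}.
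\end{proof}

\section{Fano Threefolds}

By Corollary \ref{cor:blow}, rational surfaces and rational threefolds are tautological. Many of the remaining Fano threefolds are double covers, which we treat first.

\begin{lem}\label{lem:double}
Let $Y$ be a smooth projective rational threefold, and let $L$ be a very ample line bundle with $-K_Y-L$ ample. A double cover of $Y$ branched along a smooth member of $|2L|$ is tautological.
\end{lem}

\begin{proof}
These covers are all deformation equivalent. Choose general sections $s$ of $L$ and $u$ of $L^2$. Then $D=\{s=0\}$ is a del Pezzo surface, and $Z=\{s=u=0\}$ is a smooth curve. In the total space of $L$, with fiber coordinate $z$, consider the family
\begin{align*}
(z-s)(z+s)=\epsilon u
\end{align*}
near $\epsilon=0$. Its general fiber is one of our double covers. Its total space is singular only along the copy of $Z$ where $z=\epsilon=0$, and there it has ordinary double points transversally. Blowing up the divisor $z-s=\epsilon=0$ gives a projective small resolution. The new central fiber is the transverse union of $Y$ and $\Bl_ZY$ along $D$. All strata are rational, so they are tautological and have torsion free $H_2$. We conclude by (B).
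\end{proof}

\begin{thm}\label{thm:fano}
Every smooth Fano threefold is tautological.
\end{thm}

\begin{proof}
We use the classification of Iskovskikh and Mori-Mukai, together with the known rationality results; see \cite[Chapter 12]{IP} and \cite{AB}. A smooth Fano threefold which is not rational is deformation equivalent to one of the following, or to the blowup of one of them along a smooth curve.

\begin{enumerate}
\item A complete intersection in projective space.
\item A codimension $5$ linear section of $\mathrm{Gr}(2,6)$.
\item A sextic hypersurface in $\PP(1,1,1,2,3)$.
\item A double cover of $Y$ branched in $|2L|$, where $(Y,L)$ is $(\PP^3,\OO(3))$ or $(\PP^1\times\PP^2,\OO(1,2))$, or where $2L=-K_Y$ and $Y$ is $\PP^3$, the blowup of $\PP^3$ at a point, $(\PP^1)^3$, the flag threefold, or the quintic del Pezzo threefold.
\end{enumerate}

The blowups may be ignored by Corollary \ref{cor:blow}. Case (1) is (A). A threefold in case (2) is birational to a smooth cubic threefold \cite{IP}. Case (4) is Lemma \ref{lem:double}.

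In case (3), the general sextic misses the singular points of the ambient space, so it is also a hypersurface in a toric resolution. Its Newton polytope is
\begin{align*}
\{(a,b,m_1,m_2)\in\mathbb R_{\ge0}^4:\ 3a+2b+m_1+m_2\le6\}.
\end{align*}
This is obtained from the lattice triangle $\{a,b\ge0,\ 3a+2b\le6\}$ by applying twice the operation
\begin{align*}
Q\mapsto\{(y,m):y\in Q,\ 0\le m\le\phi(y)\},
\end{align*}
with $\phi$ an integral affine function that is nonnegative on $Q$. Lattice polygons have regular unimodular triangulations, and this operation preserves their existence by the chimney lemma \cite[\S2]{HPPS}. So (C) applies.
\end{proof}

\begin{thebibliography}{AKMW}

\bibitem[AB]{AB} A. Alzati and M. Bertolini, \emph{On the rationality of Fano 3-folds with $B_2\geq2$}, Matematiche (Catania) 47 (1992).

\bibitem[ABPZ]{ABPZ} H. Arg\"uz, P. Bousseau, R. Pandharipande and D. Zvonkine, \emph{Gromov-Witten theory of complete intersections via nodal invariants}, J. Topol. 16 (2023).

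\bibitem[AKMW]{AKMW} D. Abramovich, K. Karu, K. Matsuki and J. W\l odarczyk, \emph{Torification and factorization of birational maps}, J. Amer. Math. Soc. 15 (2002).

\bibitem[B]{B} K. Behrend, \emph{The product formula for Gromov-Witten invariants}, J. Algebraic Geom. 8 (1999).

\bibitem[CG]{CG} T. Coates and A. Givental, \emph{Quantum Riemann-Roch, Lefschetz and Serre}, Ann. of Math. 165 (2007).

\bibitem[F]{F} H. Fan, \emph{Chern classes and Gromov-Witten theory of projective bundles}, Amer. J. Math. 143 (2021).

\bibitem[FP]{FP} C. Faber and R. Pandharipande, \emph{Relative maps and tautological classes}, J. Eur. Math. Soc. 7 (2005).

\bibitem[GHH]{GHH} M. Gulbrandsen, L. Halle and K. Hulek, \emph{A relative Hilbert-Mumford criterion}, Manuscripta Math. 148 (2015).

\bibitem[GP]{GP} T. Graber and R. Pandharipande, \emph{Localization of virtual classes}, Invent. Math. 135 (1999).

\bibitem[GV]{GV} T. Graber and R. Vakil, \emph{Relative virtual localization and vanishing of tautological classes on moduli spaces of curves}, Duke Math. J. 130 (2005).

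\bibitem[HL]{HL} D. Huybrechts and M. Lehn, \emph{Stable pairs on curves and surfaces}, J. Algebraic Geom. 4 (1995).

\bibitem[HLR]{HLR} J. Hu, T.-J. Li and Y. Ruan, \emph{Birational cobordism invariance of uniruled symplectic manifolds}, Invent. Math. 172 (2008).

\bibitem[HPPS]{HPPS} C. Haase, A. Paffenholz, L. Piechnik and F. Santos, \emph{Existence of unimodular triangulations: positive results}, Mem. Amer. Math. Soc. 270 (2021).

\bibitem[IP]{IP} V. Iskovskikh and Yu. Prokhorov, \emph{Fano varieties}, Encyclopaedia Math. Sci. 47, Springer, 1999.

\bibitem[J]{J} F. Janda, \emph{Gromov-Witten theory of target curves and the tautological ring}, Michigan Math. J. 66 (2017).

\bibitem[LP]{LP} M. Levine and R. Pandharipande, \emph{Algebraic cobordism revisited}, Invent. Math. 176 (2009).

\bibitem[MaR]{MaR} D. Maulik and D. Ranganathan, \emph{Gromov-Witten theory, degenerations, and the tautological ring}, arXiv:2510.04779.

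\bibitem[MM]{MM} A. Musta\c{t}\v{a} and A. Musta\c{t}\v{a}, \emph{Gromov-Witten invariants for varieties with $\CC^*$ action}, preprint, 2015.

\bibitem[Mo]{Mo} T. Mochizuki, \emph{Donaldson type invariants for algebraic surfaces}, Lecture Notes in Math. 1972, Springer, 2009.

\bibitem[MoR]{MoR} S. Molcho and E. Routis, \emph{Localization for logarithmic stable maps}, arXiv preprint, 2014.

\bibitem[R]{R} Z. Ran, \emph{A note on Hilbert schemes of nodal curves}, J. Algebra 292 (2005).

\bibitem[Te]{Te} C. Teleman, \emph{The structure of 2D semi-simple field theories}, Invent. Math. 188 (2012).

\bibitem[Th1]{Th1} M. Thaddeus, \emph{Stable pairs, linear systems and the Verlinde formula}, Invent. Math. 117 (1994).

\bibitem[Th2]{Th2} M. Thaddeus, \emph{Geometric invariant theory and flips}, J. Amer. Math. Soc. 9 (1996).

\end{thebibliography}

\end{document}
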